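\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Hm}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\epsilon}
\newcommand{\YM}{\mathcal{YM}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{The Yang-Mills Plateau problem in all supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
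We solve the Plateau problem for the Yang-Mills energy on any compact Riemannian manifold with boundary of dimension $n\ge5$. For smooth boundary data a minimizer exists, and every minimizer is smooth up to the boundary outside a compact $(n-5)$-rectifiable subset of the interior, of finite $\Hm^{n-5}$-measure. Its curvature belongs to $L^{5/2,\infty}$. The dimension and the exponent are sharp, and for simply connected structure groups the interior estimates do not depend on the boundary data.

The competitors are all $L^2$ connection forms with $L^2$ curvature. In this class we prove weak closure, the existence of Coulomb gauges under a small Morrey norm assumption, and partial regularity of stationary Yang-Mills fields. In particular the slicing condition by which Petrache and Rivi\`ere define weak connections holds automatically.

\medskip\noindent\textit{MSC classes}: 58E15, 49Q20, 53C07, 35B65.
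\end{abstract}

\section{Introduction}
\subsection{A Plateau problem for connections}
Let $(M,h)$ be a smooth compact Riemannian $n$-manifold with boundary. Let $G\subset U(N)$ be a compact Lie group, with an $\mathrm{Ad}$-invariant inner product on its Lie algebra $\g$. Given a principal $G$-bundle $P\to\partial M$ with a connection $\nabla_0$, one looks for an extension of $(P,\nabla_0)$ over $M$ whose curvature is as small as possible in $L^2$. In a trivialization a connection is a $\g$-valued $1$-form $A$, and the quantity to be minimized is
\[
\YM(A)=\int_M|F_A|^2,\qquad F_A=dA+A\wedge A .
\]
There are two basic difficulties. The energy is invariant under the changes of gauge
\[
A\mapsto A^g=g^{-1}dg+g^{-1}Ag ,
\]
so it controls no norm of $A$. Moreover $P$ need not extend over $M$, so singular bundles must be admitted. Throughout, a \emph{gauge} is a $W^{1,2}$ map into $G$, and simply connected groups are understood to be connected.

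\subsection{Critical and supercritical dimensions}
For $n\le4$ the Coulomb gauges of Uhlenbeck \cite{U} restore coercivity. Minimizers were obtained by Sedlacek \cite{Se} and, with boundary conditions, by Marini \cite{Ma}. For $n\ge5$ the embedding $W^{1,2}\subset L^4$ fails, and Sobolev connections no longer form a weakly closed class.

Petrache and Rivi\`ere \cite{PR1} therefore introduced \emph{weak connections}. These are the forms $A\in L^2$ with $F_A\in L^2$ which satisfy a slicing condition: on almost every $4$-dimensional slice, $A$ is locally gauge equivalent to a $W^{1,2}$ form. Their main results, for the flat ball $\mathbb B^5$ and simply connected $G$, are that a minimizer exists in this class and that its interior singularities are isolated. In \cite{PR2} they extended the definition to all dimensions and obtained compactness for a pseudo-distance defined through slices, leaving regularity to later work. Caniato and Rivi\`ere \cite{CR} proved Coulomb gauge extraction and $\e$-regularity for stationary weak connections in dimension $5$. They also replace an extension estimate of \cite{PR1} in which a term is missing. In general dimension, $\e$-regularity is known for connections which are assumed to be smoothly approximable (Meyer and Rivi\`ere \cite{MR}), or smooth outside a closed set of finite $\Hm^{n-4}$-measure (Tao and Tian \cite{TT}).

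To our knowledge there has been no regularity theorem for minimizers when $n\ge6$, and no boundary regularity theorem when $n\ge5$.
\begin{question}
Does the Yang-Mills Plateau problem have a solution on every manifold of dimension $n\ge5$, and what is its optimal regularity, in the interior and at the boundary?
\end{question}
We answer this question. No result of \cite{PR1,PR2,CR} is used in the proofs.

\subsection{Existence and optimal regularity of minimizers}
We impose no condition on slices. Fix a collar $\partial M\times[0,1)\subset M$, attach $\partial M\times(-1,0]$ to obtain a manifold $\hat M$, and extend $h$ smoothly. Let $\pi$ be the projection of $\partial M\times(-1,1)$ onto $\partial M$.
\begin{definition}\label{def}
For a manifold or an open set $\Omega$ let
\[
\A(\Omega)=\{A\in L^2(\Omega,\Lambda^1\otimes\g):\ \text{the distribution }dA+A\wedge A\text{ belongs to }L^2\}.
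\]
For $\phi\in\A(\partial M)$ let $\A^\phi(M)=\{A\in\A(\hat M):\ A=\pi^*\phi\text{ on }\hat M\setminus M\}$.
\end{definition}
Thus the elements of $\A^\phi(M)$ have tangential trace $\phi$ in the sense of distributions. On $\mathbb B^5$ this gives the same variational problem as in \cite{PR1}; see Corollary \ref{slices} and Remark \ref{traces}.

If $G$ is simply connected, every smooth bundle $P\to\partial M$ has a global $W^{1,2}$ section (Lemma \ref{section}). In such a section a smooth connection $\nabla_0$ is \emph{represented} by a form $\phi\in\A(\partial M)$.

\begin{theorem}[\textbf{the Yang-Mills Plateau problem in dimension $n\ge5$}]\label{main}
Let $n\ge5$, let $G$ be simply connected, and let $\phi$ represent a smooth connection $\nabla_0$ on a smooth principal $G$-bundle $P\to\partial M$. Then $\A^\phi(M)$ is not empty and $\YM$ attains its infimum on it. For every minimizer $A$ there is a compact set $S\subset M\setminus\partial M$ with the following properties.
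\begin{enumerate}
\item In suitable local gauges, $A$ is a Yang-Mills connection on a smooth bundle over $M\setminus S$. It is smooth up to the boundary, where it restricts to $(P,\nabla_0)$.
\item $S$ is $(n-5)$-rectifiable, $\Vol\{\dist(\cdot,S)<r\}\le Cr^5$ for all $r>0$, and $F_A\in L^{5/2,\infty}(M)$. In particular $\Hm^{n-5}(S)<\infty$, and $S$ is finite if $n=5$.
\item For every compact $K\subset M\setminus\partial M$,
\[
\int_K|F_A|^2+\|F_A\|_{L^{5/2,\infty}(K)}+\Hm^{n-5}(S\cap K)\le C(M,h,K,G),
\]
with a constant independent of $P$, $\nabla_0$ and $A$.
\end{enumerate}
\end{theorem}

\begin{example}[sharpness]
Let $G\ne\{1\}$ and $M=\mathbb B^5\times\mathbb T^{n-5}$. Let $P$ be pulled back from a nontrivial bundle over $\mathbb S^4$, which exists because $\pi_3(G)\ne0$. By part 1, $S$ meets every $\mathbb B^5\times\{y\}$, so $\Hm^{n-5}(S)>0$. Also $F_A\notin L^{5/2}$. Otherwise $r^{5-n}\int_{B_r(x)}|F_A|^{5/2}\to0$ for $\Hm^{n-5}$-a.e.\ $x$, and all such points are regular by H\"older's inequality and Proposition \ref{ereg}.
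\end{example}

For other groups we prescribe a bundle over $M$.
\begin{theorem}[arbitrary compact groups]\label{anyG}
Let $n\ge5$, let $G$ be any compact Lie group, and let $\nabla_0$ be a smooth connection on a smooth principal $G$-bundle $\hat P\to\hat M$. Consider the connections $\nabla_0+a$ with locally square integrable curvature, where $a\in L^2$ vanishes outside $M$. Among them $\YM$ attains its infimum, and every minimizer satisfies parts 1 and 2 of Theorem \ref{main}, with $P=\hat P|_{\partial M}$.
\end{theorem}
Part 3 fails for $G=U(1)$, since the problem is then linear.

\subsection{The weak closure result}
\begin{theorem}[\textbf{weak closure and compactness}]\label{closure}
Let $A_k\in\A(M)$ have bounded energy.
\begin{enumerate}
\item If $A_k\rightharpoonup A$ in $L^2$, then $A\in\A(M)$ and $F_{A_k}\rightharpoonup F_A$ in $L^2$.
\item If $G$ is simply connected, there are gauges $g_k$ such that a subsequence of $A_k^{g_k}$ converges strongly in $L^2$ to an element of $\A(M)$.
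\end{enumerate}
Moreover, if $G$ is simply connected, $\phi\in\A(\partial M)$ and $\A^\phi(M)\neq\emptyset$, then $\YM$ attains its infimum on $\A^\phi(M)$.
\end{theorem}
For sequences bounded in $L^p$ with $p>2$, statements like part 1 follow from compensated compactness; see \cite{CG}. Part 2 is compactness for the $L^2$ distance between gauge orbits, which dominates the pseudo-distance of \cite{PR2}.

\subsection{Coulomb gauge extraction and stationary connections}
For $p=2,4$ we use the Morrey norms
\[
\|f\|_{M^p(\Omega)}^p=\sup_{x,r}\ r^{4-n}\int_{B_r(x)\cap\Omega}|f|^p .
\]
In the next three statements $G$ is any compact Lie group and $n\ge4$.
\begin{theorem}[\textbf{Coulomb gauges}]\label{coulomb}
Let $Q=(0,1)^n$. There are $\e_*,C>0$ such that every $A\in\A(Q)$ with $\|F_A\|_{M^2(Q)}\le\e_*$ admits a gauge $g$ for which $d^*A^g=0$, the normal component of $A^g$ vanishes on $\partial Q$, and
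\[
\|A^g\|_{M^4(Q)}+\|\nabla A^g\|_{M^2(Q)}\le C\|F_A\|_{M^2(Q)} .
\]
\end{theorem}
\begin{corollary}[the slicing condition is automatic]\label{slices}
On a $4$-manifold every element of $\A$ is locally gauge equivalent to a $W^{1,2}$ form. If $A\in\A(M)$ and $f:M\to\R^{n-4}$ is smooth, the restriction of $A$ to almost every level set of $f$ has this property. Hence $\A$ coincides with the classes of weak connection forms of \cite{PR1,PR2}.
\end{corollary}
We call $A\in\A$ a \emph{stationary Yang-Mills connection} if it is critical for $\YM$ under the variations $A+t\xi$ and $\Phi_t^*A$. Here $\xi$ is a smooth form and $\Phi_t$ is the flow of a smooth vector field, both compactly supported in the interior.
\begin{theorem}[partial regularity]\label{stationary}
In the interior of $M$, a stationary Yang-Mills connection $A\in\A(M)$ is smooth in suitable local gauges outside a relatively closed set of $\Hm^{n-4}$-measure zero.
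\end{theorem}

\subsection{Plan of the paper}
Our starting point is that mollification approximates $F_A$ in $L^1$, and that this suffices to control parallel transport. In Section \ref{s:approx} we deduce the existence of radial gauges and prove Theorem \ref{coulomb}. The idea of averaging radial gauges comes from \cite{TT}. Our smooth approximants are induced connections on subbundles of a Hilbert bundle, as in \cite{NR}. The spectral projection which produces these subbundles is a familiar device in the theory of almost flat bundles.

Section \ref{s:closure} proves Theorem \ref{closure}.

Section \ref{s:reg} contains the regularity theory. We exclude energy concentration by a blow-up in the manner of Lin \cite{Lin} and Tian \cite{Ti}, followed by a comparison modelled on the dipoles of \cite{BCL}. Boundary singularities are excluded by pushing them into the interior, as Hardt and Lin \cite{HL} do for minimizing maps; see also \cite{SU}. The estimates on $S$ then follow from Y.~Wang's version \cite{W} of the stratification theorem of Naber and Valtorta \cite{NV}.

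Section \ref{s:univ} proves a universal energy bound, analogous to that of Hardt, Kinderlehrer and Lin \cite{HKL} for harmonic maps, and completes the proofs of Theorems \ref{main} and \ref{anyG}. The appendices contain the two constructions which use the topology of $G$.

\section{Approximation of nonabelian curvatures in all dimensions}\label{s:approx}
Unless stated otherwise, constants depend only on $n$, on $G$ and on its inner product. We often write $F$ for $F_A$ and $F_k$ for $F_{A_k}$.

\subsection{Calculus in $\A$}\label{calculus}
If $A\in\A(\Omega)$, then $dA\in L^1$. The mollifications $A_j$ of $A$ therefore satisfy
\begin{equation}\label{moll}
A_j\to A\ \text{ in }L^2,\qquad F_{A_j}\to F_A\ \text{ in }L^1 .
\end{equation}
This holds locally, and on all of $\Omega$ if $\Omega\subset\R^n$ is bounded and convex (dilate before mollifying). We record four elementary facts.

\smallskip\noindent(a) \emph{Changes of gauge.} If $\alpha\in L^2$, $d\alpha\in L^1$ and $f\in W^{1,2}\cap L^\infty$, then $d(f\alpha)=df\wedge\alpha+f\,d\alpha$, as one sees by mollifying $\alpha$. Hence gauges act on $\A$, and $F_{A^g}=g^{-1}F_Ag$. For the same reason they preserve the weak Yang-Mills equation $d{*F}+[A\wedge *F]=0$. Note also that $|dg|\le C(|A|+|A^g|)$.

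\smallskip\noindent(b) \emph{Pull-backs.} By \eqref{moll}, $F_{\Phi^*A}=\Phi^*F_A$ if $\Phi$ is locally Lipschitz and locally pushes Lebesgue measure forward to a measure of bounded density. In particular an element of $\A(Q)$ extends to $\R^n$ by repeated reflection.

\smallskip\noindent(c) \emph{Removable sets.} If $K$ is a compact submanifold of codimension at least $3$, then $\A(\Omega\setminus K)=\A(\Omega)$. Indeed there are cut-offs $\chi_j$ vanishing near $K$ with $\chi_j\to1$ a.e.\ and $d\chi_j\to0$ in $L^2$.

\smallskip\noindent(d) \emph{Reflection of gauges.} Let $\Omega$ be symmetric about $\{x_n=0\}$, let $\Omega^-=\Omega\cap\{x_n<0\}$, and let $g$ be a gauge on $\Omega$. Then $g'(x)=g(x)\,g(x',-|x_n|)^{-1}$ equals $1$ on $\Omega^-$, and by (a)
\begin{equation}\label{refl}
\|A^{g'}\|_{L^p(\Omega)}\le C\|A^g\|_{L^p(\Omega)}+C\|A\|_{L^p(\Omega^-)},\qquad 2\le p\le\infty .
\end{equation}

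\subsection{Radial gauges}
Let $\Omega\subset\R^n$ be open and convex, of diameter $\ell$. For $f\ge0$ and $q\ge1$,
\begin{equation}\label{segment}
\fint_\Omega\fint_\Omega\Big(\int_{[y,x]}f\,d\Hm^1\Big)^qdx\,dy\le2^n\ell^q\fint_\Omega f^q .
\end{equation}
To see this, apply Jensen's inequality and integrate $f^q(y+t(x-y))$ first in $x$ if $t\ge1/2$, and first in $y$ otherwise.

In particular a form $A\in L^2(\Omega)$ is integrable on almost every segment. Solving $\dot u+A(x-y)u=0$ along $[y,x]$ with $u(0)=1$ defines the parallel transport $U(x,y)\in G$ from $y$ to $x$. It satisfies $U(y,x)=U(x,y)^{-1}$ and
\begin{equation}\label{transport}
|U_A(x,y)-U_{A'}(x,y)|\le C\int_{[y,x]}|A-A'| .
\end{equation}

\begin{lemma}\label{radial}
Let $A\in\A(\Omega)$.
\begin{enumerate}
\item For a.e.\ $p\in\Omega$ the map $g_p=U(\cdot,p)$ is a gauge, and $|A^{g_p}(x)|\le C\int_{[p,x]}|F|$ for a.e.\ $x$.
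\item For each $q\in\{1,2\}$ there is a gauge $g$ such that
\[
\ell^q\fint_\Omega|A^g|^q+\fint_\Omega\fint_\Omega|U(x,y)-g(x)g(y)^{-1}|^q\le C\ell^{2q}\fint_\Omega|F|^q .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $A$ is smooth, then $a=A^{g_p}$ has no radial component, so $a(x)=\int_0^1t\,\iota_{x-p}F_a(p+t(x-p))\,dt$. This proves part 1 in that case.

In general take $A_j$ as in \eqref{moll}, with transports $U_j$. By \eqref{segment} and \eqref{transport} there is a subsequence along which, for a.e.\ $p$,
\[
g_j:=U_j(\cdot,p)\to g_p\ \text{ in }L^2,\qquad\int_{[p,\cdot]}|F_{A_j}|\to\int_{[p,\cdot]}|F|\ \text{ in }L^1 .
\]
The forms $dg_j+A_jg_j$ converge to $dg_p+Ag_p$ as distributions, and they are dominated by a sequence converging in $L^1$. Hence $|dg_p+Ag_p|\le C\int_{[p,\cdot]}|F|$. By \eqref{segment} the right side is in $L^2$ for a.e.\ $p$, and then $g_p\in W^{1,2}$.

For part 2, use \eqref{segment} to choose $p$ so that $g=g_p$ satisfies the bound on the first term. Since $g$ is absolutely continuous on almost every segment, the transport of $A^g$ is $g(x)^{-1}U(x,y)g(y)$. Compare $A^g$ with $0$ in \eqref{transport} and apply \eqref{segment} again to bound the second term.
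\end{proof}

\begin{lemma}[averaged radial gauge]\label{averaged}
Let $B$ be a ball and $\Omega\subset B$ a connected Lipschitz domain. There are $\tau_0,C>0$, depending also on $B$ and $\Omega$, with the following property. If $A\in\A(B)$ and
\[
\tau:=\sup_{x\in\Omega}\int_B|x-y|^{1-n}|F(y)|\,dy\le\tau_0,
\]
then there is a gauge $g$ on $\Omega$ with $\|A^g\|_{L^\infty(\Omega)}\le C\tau$.
\end{lemma}
\begin{proof}
Take $g_0$ from Lemma \ref{radial}(2) on $B$ with $q=1$, and consider the matrix-valued $W^{1,2}$ map $s(x)=\fint_BU(x,p)g_0(p)\,dp$. Then $\|s-g_0\|_{L^1}\le C\|F\|_{L^1}\le C\tau$. Lemma \ref{radial}(1) and polar coordinates about $x$ give
\[
|ds+As|(x)\le C\fint_B\int_{[p,x]}|F|\,dp\le C\tau\qquad\text{for a.e. }x\in\Omega .
\]
On almost every line write $s=u\tilde s$, where $u\in G$ is the parallel transport along that line. Then $\dist(s,G)=\dist(\tilde s,G)$ and $|\tilde s'|\le|ds+As|$. So the function $\dist(s,G)$ has gradient and mean at most $C\tau$ on $\Omega$, and it is therefore bounded by $C\tau$.

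For small $\tau$ put $g=\operatorname{pr}(s)$, where $\operatorname{pr}$ is the nearest point projection onto $G$. It commutes with left multiplication by $G$, so $dg+Ag=d\operatorname{pr}_s(ds+As)$. The estimate follows.
\end{proof}

\subsection{Proof of Theorem \ref{coulomb}}
We use the following known result.
\begin{theorem}[{\cite[Sections 3 and 4]{TT}; see also \cite{MR}}]\label{smoothcoulomb}
For every compact group, Theorem \ref{coulomb} holds if $A$ is smooth on $\overline Q$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{coulomb}]
Put $\e=\|F\|_{M^2(Q)}$ and extend $A$ to $\R^n$ by reflection. For $0<r<1$ let
\[
\eta(x)=r^2\Big(\fint_{B_r(x)}|F|^2\Big)^{1/2}.\qquad\text{Then}\quad\eta\le C\e,\qquad\|r^{-2}\eta\|_{M^2(Q)}\le C\e,
\]
because $r^{-4}\eta^2$ is an average of translates of $|F|^2$.

\medskip\noindent\textbf{Step 1.} \textit{A smooth connection at scale $r$.}
Fix a real $\psi\in C_c^\infty(B_1)$ with $\int\psi^2=1$, and let $\psi_x(y)=r^{-n/2}\psi((y-x)/r)$. Let $K_x$ be the operator on $H=L^2(\R^n,\mathbb C^N)$ with kernel
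\[
\psi_x(y)\,U(y,z)\,\psi_x(z).
\]
It is self-adjoint and Hilbert-Schmidt, and it depends smoothly on $x$.

Fix $x_0$, and let $g$ be given by Lemma \ref{radial}(2) on $B_r(x_0)$ with $q=2$. For $x$ near $x_0$ define an isometric embedding $J_x:\mathbb C^N\to H$ by $J_xv=\psi_x\,gv$. Writing $d$ for the differential in $x$, we have $\|dJ\|\le C/r$ and $J^*dJ=\int\psi_x\,d\psi_x=0$. The projection $\Pi^0_x=J_xJ_x^*$ has kernel $\psi_x(y)g(y)g(z)^{-1}\psi_x(z)$. Estimating Hilbert-Schmidt norms by Lemma \ref{radial}(2), we get
\[
\|K-\Pi^0\|+r\|dK-d\Pi^0\|\le C\eta\qquad\text{at }x_0 .
\]
For small $\e$ the spectrum of every $K_x$ thus lies within $1/4$ of $\{0,1\}$. The formula
\[
\Pi_x=\frac1{2\pi i}\oint_{|\lambda-1|=1/2}(\lambda-K_x)^{-1}d\lambda
\]
defines a smooth family of orthogonal projections of rank $N$. The same formula applied to $\Pi^0$ returns $\Pi^0$, so the resolvent identity yields
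\begin{equation}\label{proj}
\|\Pi-\Pi^0\|+r\|d\Pi-d\Pi^0\|\le C\eta\qquad\text{at }x_0 .
\end{equation}

The ranges of the $\Pi_x$ form a smooth Hermitian bundle, with the unitary connection $\Pi\circ d$ of curvature $\Pi\,d\Pi\wedge d\Pi\,\Pi$. The corresponding expression for $\Pi^0$ vanishes, because $J$ is a parallel frame. By \eqref{proj} the curvature of $\Pi\circ d$ is at most $Cr^{-2}\eta$ at every point.

Theorem \ref{smoothcoulomb} for the group $U(N)$ now provides a unitary frame $e_x:\mathbb C^N\to\operatorname{ran}\Pi_x$ over $Q$ such that $a_r=e^*de$ satisfies
\begin{equation}\label{ar}
\|a_r\|_{M^4(Q)}+\|\nabla a_r\|_{M^2(Q)}\le C\e .
\end{equation}

\noindent\textbf{Step 2.} \textit{The limit $r\to0$.}
Let $I_xv=\psi_xv$, and let $u_r=I^*e$. This is a bounded map from $Q$ to $N\times N$ matrices. Differentiating $e=\Pi e$ gives $de=(d\Pi)e+ea_r$, hence
\[
du_r-u_ra_r=(dI^*+I^*d\Pi)\,e .
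\]
We evaluate this at $x_0$, with $g$ and $J$ as above. Put $w=J^*e$ and $\bar g(x)=I_x^*J_x=\int\psi_x^2\,g$. By \eqref{proj} we have $e=Jw+O(\eta)$. Since $(d\Pi^0)J=dJ$, it follows that
\[
w^*w=1+O(\eta),\qquad u_r=\bar gw+O(\eta),\qquad du_r-u_ra_r=(d\bar g)\,w+O(\eta/r).
\]
Let $\omega_r(x)=\fint_{B_r(x)}|A(y)-A(x)|\,dy$. By the choice of $g$,
\[
d\bar g=\int\psi_{x_0}^2\,(gA^g-Ag)=-A(x_0)\,\bar g+O(\eta/r+\omega_r).
\]
Poincar\'e's inequality gives $\dist(\bar g,G)\le Cr\fint_{B_r(x_0)}|dg|$. Altogether we obtain, a.e.\ in $Q$, two estimates in which $g$ no longer appears:
\begin{align*}
|du_r+Au_r-u_ra_r|&\le C(\eta/r+\eta|A|+\omega_r),\\
\dist(u_r,U(N))&\le C(\eta+r|A|+r\omega_r).
\end{align*}
The right sides are bounded in $L^2(Q)$ and tend to zero in $L^1(Q)$. So $u_r$ and $a_r$ are bounded in $W^{1,2}$. A subsequence converges strongly in $L^2$ to a pair $(u,a)$ with $u\in W^{1,2}(Q,U(N))$ and $A^u=a$, and $a$ satisfies \eqref{ar}.

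\medskip\noindent\textbf{Step 3.} \textit{Reduction of the structure group to $G$.}
Split $\mathfrak u(N)=\g\oplus\g^\perp$. Let $v=u^{-1}$ and let $f=vG:Q\to X:=U(N)/G$. Since $a^v=A$ is $\g$-valued, we have $(v^{-1}dv)^\perp=-(v^{-1}av)^\perp$. Therefore $|df|\le C|a|$.

Embed $X$ in a Euclidean space and extend $f$ and $a$ by reflection. By Poincar\'e's inequality and \eqref{ar}, all mollifications of $f$ stay within $C\e$ of $X$. Projecting them onto $X$ gives smooth maps $f_j\to f$ with $\|df_j\|_{M^4(Q)}\le C\e$. Let $a_j$ be mollifications of $a$, and let $v_j:\overline Q\to U(N)$ be smooth lifts of $f_j$.

Write $a_j^{v_j}=c_j+m_j$, with $c_j$ valued in $\g$ and $m_j$ in $\g^\perp$. Then $|m_j|\le C(|df_j|+|a_j|)$. Because $[\g,\g^\perp]\subset\g^\perp$,
\[
F_{c_j}=\big(v_j^{-1}F_{a_j}v_j-m_j\wedge m_j\big)^{\g},\qquad\text{so}\qquad\|F_{c_j}\|_{M^2(Q)}\le C\e .
\]
Multiplying $v_j$ on the right by a $G$-valued map changes $c_j$ by that gauge. By Theorem \ref{smoothcoulomb} for $G$, we may thus assume that $c_j$ satisfies the conclusions of Theorem \ref{coulomb}, with bound $C\e$.

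Then $dv_j$ is bounded in $L^4$. A subsequence of $v_j$ converges to a lift $\tilde v$ of $f$, so that $g=u\tilde v$ takes values in $G$. The form $A^g=a^{\tilde v}$ is the weak limit of $c_j+m_j$. Being $\g$-valued, it is the weak limit of $c_j$, and it inherits the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slices}]
For $n=4$ the $M^2$ norm is the $L^2$ norm, so Theorem \ref{coulomb} applies on small cubes. In higher dimension use \eqref{moll} and the coarea formula. Along a subsequence, the convergences \eqref{moll} hold locally on almost every level set of $f$, and $A$ and $F$ are square integrable there. Hence the restriction of $A$ belongs to $\A$.
\end{proof}

\section{Weak closure and existence of minimizers}\label{s:closure}
\subsection{Weak continuity of the curvature}
\begin{proof}[Proof of Theorem \ref{closure}, part 1]
We work in a chart, and may assume that $F_k\rightharpoonup\mathsf F$ in $L^2$. We must show that the distribution $F_A-\mathsf F$ vanishes.

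Let $B$ be a ball of radius $r$, and put $E_B=\liminf_k\int_B|F_k|^2$. Pass to a subsequence realizing this limit. Lemma \ref{radial} gives gauges $g_k$ on $B$ such that $a_k=A_k^{g_k}$ satisfies $\int_B|a_k|^2\le Cr^2\int_B|F_k|^2$. The $g_k$ are bounded in $W^{1,2}$, so we may assume that $g_k\to g$ weakly in $W^{1,2}$ and a.e. Then $a_k\rightharpoonup a:=A^g$ and $F_{a_k}\rightharpoonup g^{-1}\mathsf Fg$ in $L^2$. Consequently
\[
\nu:=F_a-g^{-1}\mathsf Fg=a\wedge a-\lim_k a_k\wedge a_k
\]
is a measure on $B$, of mass at most $Cr^2E_B$.

Denote mollification by a subscript $\delta$. Then $F_{a_\delta}=g^{-1}\mathsf Fg+\nu_\delta+o(1)$ in $L^1_{loc}(B)$. Since $(a_\delta)^{g^{-1}}\to A$ in $L^2_{loc}(B)$, the curvatures $gF_{a_\delta}g^{-1}$ converge to $F_A$ as distributions. For every test form $\zeta$ supported in $B$ we deduce
\[
|\langle F_A-\mathsf F,\zeta\rangle|\le Cr^2E_B\|\zeta\|_{L^\infty}.
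\]
Now decompose an arbitrary test form by a partition of unity subordinate to balls of radius $r$ with bounded overlap. This gives $|\langle F_A-\mathsf F,\zeta\rangle|\le Cr^2\|\zeta\|_{L^\infty}\sup_k\|F_k\|_{L^2}^2$. Let $r\to0$.
\end{proof}

\subsection{Global gauges}
In the rest of this section $G$ is simply connected, and constants may depend on $(M,h)$.
\begin{lemma}\label{coercive}
Every $A\in\A(M)$ has a gauge with $\|A^g\|_{L^2}\le C(1+\|F_A\|_{L^2})$. Every $A\in\A^\phi(M)$ has a gauge, equal to $1$ outside $M$, with $\|A^g\|_{L^2}\le C(1+\|F_A\|_{L^2(\hat M)}+\|\phi\|_{L^2})$.
\end{lemma}
\begin{proof}
Take finitely many coordinate balls or half-balls $B_i$, with cut-offs $\psi_i$ supported in them, such that the sets $\{\psi_i=1\}$ cover $M$. Lemma \ref{radial} gives gauges $g_i$ on $B_i$ satisfying the required bound. For the second statement use balls of $\hat M$, either interior to $M$ or symmetric about $\partial M$, and arrange by \eqref{refl} that $g_i=1$ outside $M$.

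Suppose that a global gauge $g$ satisfies the bound on $W=\bigcup_{j<i}\{\psi_j=1\}$; initially $g=1$. The map $u=g^{-1}g_i$ satisfies $|du|\le C(|A^g|+|A^{g_i}|)$. Apply Lemma \ref{HL} to $u$, $\psi_i$ and $W\cap B_i$, and extend the resulting $\tilde u$ by $1$. The gauge $g\tilde u$ equals $g_i$ on $\{\psi_i=1\}$, and it satisfies the bound on $W$ with a larger constant. In the second case it still equals $1$ outside $M$. We conclude by induction on $i$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{closure}]
By Lemma \ref{coercive}, a minimizing sequence in $\A^\phi(M)$ may be taken bounded in $L^2(\hat M)$. The proof of part 1 is local, so a weak limit belongs to $\A^\phi(M)$ and the curvatures converge weakly. The limit is a minimizer by lower semicontinuity.

For part 2 we may similarly assume that $A_k\rightharpoonup A\in\A(M)$. Fix a small $r$. Choose the $B_i$ above with radii comparable to $r$, and so that they form a number of disjoint families which is bounded independently of $r$. Lemma \ref{radial} gives gauges $g_{k,i}$ on $B_i$. Along a subsequence $g_{k,i}\rightharpoonup g_i$ in $W^{1,2}$, and
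\[
\sum_i\int_{B_i}\big(|A_k^{g_{k,i}}|^2+|A^{g_i}|^2\big)\le Cr^2 ,
\]
where $C$ now depends also on the energy bound.

We treat one family at a time. Let $W$ be the union of the sets $\{\psi_i=1\}$ over the families already treated. Suppose that we have global gauges $v_k\to1$ in $L^2$ with
\[
\limsup_k\|A_k^{v_k}-A\|_{L^2(W)}\le Cr .
\]
On a ball $B_i$ of the next family put $u_k=(v_kg_i)^{-1}g_{k,i}$. Then $u_k\to1$ in $L^2$, and
\[
|du_k|\le C\big(|A_k^{v_k}-A|+|A^{g_i}|+|A_k^{g_{k,i}}|\big).
\]
Take $\tilde u_k$ from Lemma \ref{HL}, and replace $v_k$ on $B_i$ by $v_k'=v_kg_i\tilde u_kg_i^{-1}$. Again $v_k'\to1$ in $L^2$. On $\{\psi_i=1\}$ we have $|A_k^{v_k'}-A|=|A_k^{g_{k,i}}-A^{g_i}|$, while on $W\cap B_i$
\[
|A_k^{v_k'}-A|\le C\big(|d\tilde u_k|+|A_k^{v_k}-A|+|A^{g_i}|\big).
\]
As $(u_k-1)d\psi_i\to0$ in $L^2$, the inductive hypothesis holds on the enlarged set. After the last family, $\limsup_k\|A_k^{v_k}-A\|_{L^2(M)}\le Cr$. A diagonal argument as $r\to0$ finishes the proof.
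\end{proof}

\begin{rmk}[traces]\label{traces}
In \cite{PR1} the boundary condition requires that the slices $A(t)$ on $\partial M\times\{t\}$ satisfy $\inf_u\|A(t)^u-\phi\|_{L^2}\to0$ as $t\downarrow0$ outside a null set. This selects the same gauge classes as Definition \ref{def}. Indeed, repeat the proof of Lemma \ref{radial}(1) with the segments $\{x\}\times[t_0,t]$, for a generic $t_0$. It gives a gauge on the collar in which $A=a(t)$ has no $dt$-component. Then $\partial_ta=\iota_{\partial_t}F_a\in L^2$, so $t\mapsto a(t)\in L^2(\partial M)$ is uniformly continuous. For $A\in\A^\phi(M)$, continuity across $t=0$ gives the condition of \cite{PR1}. Conversely that condition gives $a(0)^u=\phi$ for some gauge $u$, because gauge orbits are closed in $L^2$. Then $a^{u\circ\pi}$ matches $\pi^*\phi$ at $t=0$, and Lemma \ref{HL} extends the resulting gauge from a smaller collar to $M$.
\end{rmk}

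\section{Regularity results}\label{s:reg}
In this section $G$ is any compact Lie group. We treat interior and boundary points together. Let $D$ be either $\R^n$ or a half-space $\{x_n>\text{const}\}$, and let $\Omega\subset\R^n$ be a ball of radius at most $20$.
\begin{definition}
Let $h$ be a smooth metric and $A_0$ a smooth $\g$-valued form on $\Omega$, with
\[
\|h_{ij}-\delta_{ij}\|_{C^3}+\|A_0\|_{C^3}\le\kappa .
\]
We call $A\in\A(\Omega)$ a \emph{$\kappa$-minimizer} if $A=A_0$ on $\Omega\setminus D$, and $A$ minimizes the $h$-energy among all $A'\in\A(\Omega)$ such that $A'-A$ has compact support in $\Omega\cap\overline D$. A point is \emph{regular} if near it there is a gauge $g$, equal to $1$ off $D$, such that $A^g$ is smooth on $\overline D$.
\end{definition}
Minimality is preserved by all gauges. The class of $\kappa$-minimizers is preserved by gauges equal to $1$ off $D$, and by pull-back under $x\mapsto x_0+rx$ with $r\le1$.

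Consider a minimizer in Theorem \ref{main} or \ref{anyG}, a point of $M$, and a chart in which $h$ is Euclidean at that point. Rescaling by $r$ gives a $\kappa$-minimizer with $\kappa=O(r)$. At a boundary point in Theorem \ref{main}, one first writes $\phi=\phi_0^u$, with $\phi_0$ the form of $\nabla_0$ in a smooth local section of $P$, and applies the gauge $u^{-1}\circ\pi$.

We always assume $\kappa$ small. Norms are Euclidean unless marked by $h$, and
\[
\theta(x,r)=r^{4-n}\int_{B_r(x)}|F|^2 .
\]
Sections \ref{s:mono} and \ref{s:ereg} use only first variations. They therefore apply also to stationary Yang-Mills connections, with $D=\R^n$ and $n\ge4$.

\subsection{Monotonicity up to the boundary}\label{s:mono}
Call a ball $B_R(x)\subset\Omega$ \emph{adapted} if $B_R(x)\subset D$ or $x\in\partial D$. Suppose that $B_{2r}(x)$ is adapted. Choose affine coordinates $y$ centred at $x$ in which $h(x)$ is Euclidean and $D$ keeps its form. They differ from a translation by a linear map $1+O(\kappa)$. In these coordinates let
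\[
T_{ij}=|F|^2\delta_{ij}-2\sum_l\langle F_{il},F_{jl}\rangle,\qquad|F|^2=\sum_{i<j}|F_{ij}|^2,\qquad\nu=y/|y| .
\]
\begin{lemma}
Let $X$ be a smooth vector field supported in $\{|y|\le r\}$, with $X_n\le0$ on $\partial D$. Then
\begin{equation}\label{stat}
r^{4-n}\int\sum_{i,j}T_{ij}\,\partial_iX_j\le C\kappa r\|\nabla X\|_{L^\infty}\big(1+\theta(x,2r)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Phi_t$ be the flow of $X$. By a change of variables, the derivative at $t=0$ of the $h$-energy of $\Phi_t^*A$ is $-\int\sum T_{ij}\partial_iX_j$, up to an error $C\kappa r\|\nabla X\|_{L^\infty}\|F\|^2_{L^2(B_{2r}(x))}$. This proves the lemma if $B_{2r}(x)\subset D$.

If $x\in\partial D$, Lemma \ref{radial} and \eqref{refl} allow us to assume that $\|A\|_{L^2}\le C(r\|F\|_{L^2}+r^{n/2})$, with norms taken on $B_{2r}(x)$. For $t\ge0$ the flow maps the complement of $D$ into itself. Hence $A_t=\Phi_t^*A+b_t$, with $b_t=A_0-\Phi_t^*A_0$, is a competitor. For small $t$ we have $|b_t|+|db_t|\le Ct\kappa\|\nabla X\|_{L^\infty}$, so
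\[
\|F_{A_t}-\Phi_t^*F\|_{L^2}\le Ct\kappa\|\nabla X\|_{L^\infty}\big(r^{n/2}+r\|F\|_{L^2}\big).
\]
Compare the energies of $A$ and $A_t$, divide by $t$, and let $t\downarrow0$.
\end{proof}

Fix a smooth nonincreasing $\varphi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\Theta(r)=r^{4-n}\int\varphi(|y|/r)|F|^2dy$. Both fields $X=\pm\varphi(|y|/r)\,y$ are allowed in \eqref{stat}. They give the following form of Price's formula \cite{Pri}:
\begin{equation}\label{mono}
r\Theta'(r)=2r^{4-n}\int\Big|\varphi'\Big(\frac{|y|}r\Big)\Big|\,\frac{|y|}r\,|\iota_\nu F|^2\,dy+O\big(\kappa r(1+\theta(x,2r))\big).
\end{equation}

\begin{lemma}\label{morrey}
If $B_R(x)\subset\Omega$, then $\theta(z,s)\le C(\theta(x,R)+\kappa)$ for all $z\in B_{R/8}(x)$ and $s\le R/8$.
\end{lemma}
\begin{proof}
Suppose first that $B_R(x)$ is adapted. Since $\theta(x,r/4)\le C\Theta(r)\le C\theta(x,2r)$, integration of \eqref{mono} gives
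\[
\sup_{[s,R]}\theta(x,\cdot)\le C\theta(x,R)+C\kappa\Big(1+\sup_{[s,R]}\theta(x,\cdot)\Big).
\]
Absorbing the last term proves the estimate for concentric adapted balls.

In general let $t=\dist(z,\partial D)$. The ball $B_{\min(t,R/8)}(z)$ is either adapted or disjoint from $D$, and in the latter case $|F|\le C\kappa$ on it. So it suffices to treat $t\le s\le R/8$. Then $B_s(z)\subset B_{2s}(z')\subset B_{R/2}(z')\subset B_R(x)$, where $z'\in\partial D$ is nearest to $z$, and the adapted case applies at $z'$.
\end{proof}

\subsection{$\e$-regularity}\label{s:ereg}
\begin{proposition}\label{ereg}
There are $\e_0,c>0$ with the following property. If $\kappa\le\e_0$, $B_r(x)\subset\Omega$, $r\le1$ and $\theta(x,r)\le\e_0$, then all points of $B_{cr}(x)$ are regular, and $|F|\le(cr)^{-2}$ there.
\end{proposition}
\begin{proof}
By Lemma \ref{morrey}, covering and rescaling, we may assume that $B_1$ is adapted and that $\|F\|_{M^2(B_1)}+\kappa\le\e$, with $\e$ as small as we wish. It suffices to prove regularity and a uniform bound for $F$ on a fixed smaller ball.

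\medskip\noindent\textbf{Step 1.} \textit{Decay of the energy.}
For this step only, use the gauge of Theorem \ref{coulomb} on a cube containing $B_{c_1}$. In it $A\in W^{1,2}\cap L^4$, so the Bianchi identity $dF=-[A\wedge F]$ holds on the whole cube. The Fefferman-Phong inequality \cite{Fe} gives
\begin{equation}\label{FP}
\big\||A|\,\xi\big\|_{L^2}\le C\|A\|_{M^4}\|\nabla\xi\|_{L^2}\le C\e\|\nabla\xi\|_{L^2}\qquad\text{for }\xi\in C_c^\infty(B_{c_1}).
\end{equation}
Let $B=B_s(z)\subset B_{c_1}$ be adapted. For a form $\alpha$ on $B$ put $\tilde\alpha=\alpha$ if $B\subset D$. Otherwise put $\tilde\alpha=\alpha-\varsigma^*\alpha$, where $\varsigma$ is the reflection in $\partial D$.

If $\xi\in C_c^\infty(B)$ is a $1$-form, the tangential part of $\tilde\xi$ vanishes on $\partial D$. Thus $A+t1_D\tilde\xi$ is a competitor, and
\[
\int_D\langle F,d\tilde\xi+[A\wedge\tilde\xi]\rangle_h\,d\mathrm{vol}_h=0 .
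\]
Let $\tau=\e(\|F\|_{L^2(B)}+s^{n/2})$. Using \eqref{FP}, the closeness of $h$ to the Euclidean metric, and $|F|\le C\e$ off $D$, we obtain
\[
\Big|\int_B\langle\tilde F,d\xi\rangle\Big|=\Big|\int_B\langle F,d\tilde\xi\rangle\Big|\le C\tau\|\nabla\xi\|_{L^2}.
\]
The Bianchi identity and \eqref{FP} likewise give $|\int\langle\tilde F,d^*\omega\rangle|\le C\tau\|\nabla\omega\|_{L^2}$ for $3$-forms $\omega\in C^\infty_c(B)$. Taking $\xi=d^*\zeta$ and $\omega=d\zeta$, we find
\[
\Big|\int_B\langle\tilde F,\Delta\zeta\rangle\Big|\le C\tau\|\nabla^2\zeta\|_{L^2}=C\tau\|\Delta\zeta\|_{L^2}\qquad\text{for }\zeta\in C_c^\infty(B).
\]
So the orthogonal projection of $\tilde F$ onto the $L^2$-closure of $\Delta C_c^\infty(B)$ has norm at most $C\tau$. The remainder is harmonic by Weyl's lemma. Since $\tilde F=F+O(\e)$ on $B\cap D$, it follows that
\[
\|F\|_{L^2(B_{\lambda s}(z))}\le C(\lambda^{n/2}+\e)\|F\|_{L^2(B_s(z))}+C\e s^{n/2},\qquad0<\lambda<1 .
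\]
Choose $\lambda$, and then $\e$, so that $C(\lambda^{n/2}+\e)\le\frac12\lambda^{(n-1)/2}$. Iterate, and pass from adapted balls to arbitrary ones as in Lemma \ref{morrey}. The result is
\begin{equation}\label{decay}
\int_{B_s(z)}|F|^2\le C\e^2s^{n-1}\qquad\text{for }z\in B_{c_2},\ s\le2c_2 .
\end{equation}

\noindent\textbf{Step 2.} \textit{A bounded gauge.}
Summing \eqref{decay} over dyadic radii gives $\int_{B_{c_2}}|z-y|^{1-n}|F(y)|\,dy\le C\e$ for $z\in B_{c_2}$. Return to the original form $A$. By Lemma \ref{averaged} and \eqref{refl}, after a gauge equal to $1$ off $D$ we have $\|A\|_{L^\infty(B_{c_2})}\le C\e$.

\medskip\noindent\textbf{Step 3.} \textit{Elliptic regularity.}
Let $p=4n$. Fix a smooth domain $\Omega'$ with $B_{c_2/2}\cap D\subset\Omega'\subset B_{c_2}\cap D$. The map
\[
W^{1,p}_0(\Omega',\g)\times L^p\to W^{-1,p},\qquad(v,A)\mapsto d_h^*(A^{\exp v}),
\]
is smooth. Its derivative in $v$ at $(0,0)$ is the Dirichlet Laplacian, which is invertible. The implicit function theorem gives a gauge, equal to $1$ outside $\Omega'$, in which $d_h^*A=0$ on $\Omega'$ and $\|A\|_{L^p}\le C\e$.

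Now $d(A-A_0)\in L^2$, and $A-A_0$ vanishes off $D$. By the Gaffney-Friedrichs inequality, $A$ is in $W^{1,2}$ on $D$ near the origin. It is a weak solution there of
\[
\Delta_hA=-d_h^*(A\wedge A)\pm*[A\wedge*F],
\]
with the boundary conditions $i^*A=i^*A_0$ and $d_h^*A=0$ on $\partial D$. These are the relative boundary conditions for the Hodge Laplacian, so the usual local $L^q$ and Schauder estimates apply \cite[Chapters 6 and 7]{Mo}.

We have $A\wedge A\in L^{2n}$. If $A\in W^{1,q}$, then $|A||F|\in L^m$ with $1/m=1/q+1/(4n)$. Each application of the estimates therefore lowers $1/q$ by $3/(4n)$, until $q=2n$. At that point $A$ is bounded and the right side lies in $L^{2n}$. This gives a uniform $W^{2,2n}$ bound, hence a uniform bound for $F$. Schauder theory then gives smoothness up to $\partial D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stationary}]
The regular set is open. Since $|F|^2\in L^1$, we have $\theta(x,r)\to0$ as $r\to0$ for $\Hm^{n-4}$-a.e.\ $x$. These points are regular by Proposition \ref{ereg}.
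\end{proof}

\subsection{Minimizers do not concentrate energy}
From now on $n\ge5$.
\begin{proposition}\label{noconc}
Let $A_k$ be $\kappa_k$-minimizers of bounded energy, for fixed $\Omega$ and $D$. Suppose that $\kappa_k\to0$ and $|F_k|^2dx\rightharpoonup\mu$. Then $\mu$ is absolutely continuous with respect to Lebesgue measure. Moreover there is a relatively closed set $\Sigma$ with $\Hm^{n-4}(\Sigma)=0$, outside which every point has a neighbourhood where, for large $k$, the $A_k$ are regular with uniformly bounded curvature.
\end{proposition}
\begin{proof}
\textbf{Step 1.} \textit{Reduction to concentration on a plane.}
The measure $\mu$ is carried by $\overline D$. In \eqref{mono} let $k\to\infty$, and then let $\varphi\uparrow1_{[0,1)}$. This shows that $r^{4-n}\mu(B_r(x))$ is nondecreasing for small $r$, so it has a finite limit $\theta_\mu(x)$ as $r\to0$, at every point.

Let $\Sigma=\{\theta_\mu\ge\e_0/2\}$. By Proposition \ref{ereg}, each point outside $\Sigma$ has a neighbourhood as in the statement. There $\mu$ has bounded Lebesgue density and $\theta_\mu=0$. So $\Sigma$ is closed, and the lower density bound gives $\Hm^{n-4}(\Sigma)\le C\mu(\Sigma)$. It remains to prove that $\mu(\Sigma)=0$.

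Suppose not. By Besicovitch's differentiation theorem, $\mu(B_r(x)\cap\Sigma)/\mu(B_r(x))\to1$ for $\mu$-a.e.\ $x\in\Sigma$. Hence the $(n-4)$-dimensional density of $\mu|_\Sigma$ exists and is positive and finite almost everywhere. By Preiss' theorem \cite{Pre}, such a measure is rectifiable. At some point of $\Sigma$ the blow-ups of $\mu$ therefore converge to $\vartheta\,\Hm^{n-4}|_L$, where $\vartheta>0$ and $L$ is a linear subspace.

Passing to a diagonal sequence, we may assume that $\Omega=B_4$ and $\mu=\vartheta\,\Hm^{n-4}|_L$. Here either $D=\R^n$, or $D=\{x_n>0\}$; in the second case $L\subset\overline D$ forces $L\subset\partial D$. After a rotation we write $x=(y,z)\in\R^{n-4}\times\R^4$, with $L=\{z=0\}$ and $x_n=z_4$.

\medskip\noindent\textbf{Step 2.} \textit{Confining the connection to a thin tube.}
Fix $0<\delta<1/4$, and set
\[
Z=\{|y|<2,\ |z|<1\},\qquad Z_\delta=Z\cap\{|z|>\delta\}.
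\]
By Lemma \ref{radial} and \eqref{refl} we may assume that $A_k$ is bounded in $L^2(B_3)$. The energy concentrates on a closed null set, so $F_k\to0$ in $L^1(B_3)$. Also $F_k$ is locally uniformly bounded away from $L$. Hence
\[
\sup_{x\in Z_\delta}\int_{B_3}|x-x'|^{1-n}|F_k(x')|\,dx'\to0 .
\]
Lemma \ref{averaged} and \eqref{refl} give gauges $g_k$ on $Z_\delta$, equal to $1$ off $D$, such that $A_k^{g_k}\to0$ in $L^\infty(Z_\delta)$. They are bounded in $W^{1,2}$.

Extend $g_k$ to $|z|<\delta$ by $g_k(y,z)=g_k(y,(2\delta-|z|)z/|z|)$. Polar coordinates in $\R^4$ show that the extensions are bounded in $W^{1,2}(Z)$, and they still equal $1$ off $D$. Replace $A_k$ by $A_k^{g_k}$.

Let $\chi(z)$ be a cut-off equal to $1$ for $|z|\le\delta$ and to $0$ for $|z|\ge2\delta$. With $A_{0,k}$ the boundary data, write
\[
A_k=a_k+b_k,\qquad a_k=\chi\,(A_k-A_{0,k}),\qquad b_k=(1-\chi)A_k+\chi A_{0,k}.
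\]
Then $\|b_k\|_{L^\infty(Z)}+\|db_k\|_{L^2(Z)}\to0$. So for every sequence $a_k'$ bounded in $L^2(Z)$,
\begin{equation}\label{addb}
\|F_{a_k'+b_k}-F_{a_k'}\|_{L^2(Z)}\to0 .
\end{equation}
The form $a_k$ vanishes off $D$ and for $|z|\ge2\delta$. We extend it by zero to all $z\in\R^4$.

\medskip\noindent\textbf{Step 3.} \textit{Cutting the tube.}
For $1-\delta<|y|<1$ put
\[
s=\frac{|y|-1+\delta}\delta\in(0,1),\qquad\Phi(y,z)=\Big((2-|y|)\frac y{|y|},\ \frac zs\Big).
\]
This is a diffeomorphism onto $\{1<|y|<1+\delta\}\times\R^4$, and it extends by the identity across $|y|=1$. Define
\[
a_k'=a_k\ \text{ for }|y|\ge1,\qquad a'_k=\Phi^*a_k\ \text{ for }1-\delta<|y|<1,\qquad a_k'=0\ \text{ for }|y|\le1-\delta .
\]
On the support of $\Phi^*a_k$ we have $|z|\le2\delta s$. There $|d\Phi|\le C/s$ and $|\det d\Phi|\ge s^{-4}$, with $C$ independent of $\delta$. Thus $a_k'$ is bounded in $L^2$, and
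\begin{equation}\label{dipole}
\int_{\{1-\delta<|y|<1\}}|\Phi^*F_{a_k}|^2\le C\int_{\{1<|y|<1+\delta\}}|F_{a_k}|^2 .
\end{equation}
Let $K=\{|y|=1-\delta,\ z=0\}$. The form $a_k'$ vanishes near every point of $\{|y|\le1-\delta\}\setminus K$. By (b) and (c) of Section \ref{calculus}, it belongs to $\A(Z\setminus K)=\A(Z)$. It vanishes off $D$, because $\Phi$ preserves the sign of $z_4$.

Therefore $a_k'+b_k$ is a competitor for $A_k$, and it differs from $A_k$ only in $\{|y|\le1,\ |z|\le2\delta\}$. Minimality, \eqref{addb} and \eqref{dipole} give in the limit
\[
\vartheta\,\Hm^{n-4}(L\cap\{|y|<1\})\le C\vartheta\,\Hm^{n-4}(L\cap\{1\le|y|\le1+\delta\})\le C\vartheta\delta .
\]
This is false for small $\delta$.
\end{proof}

\subsection{Regularity at the boundary}
\begin{proposition}\label{boundary}
For a $\kappa$-minimizer every point of $\Omega\cap\partial D$ is regular.
\end{proposition}
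\begin{proof}
Use the coordinates $y$ of Section \ref{s:mono} at the given point. By Lemma \ref{morrey}, $\theta(0,r)$ is bounded. Integrating \eqref{mono} against $dr/r$ shows that $|y|^{4-n}|\iota_\nu F|^2$ is integrable near $0$.

Let $A_k$ be the rescalings of $A$ by $r_k\to0$. They are $\kappa_k$-minimizers on $B_4$ of bounded energy, with $\kappa_k\to0$, and $\iota_\nu F_k\to0$ in $L^2(B_4)$. We may assume that $|F_k|^2dy\rightharpoonup\mu$.

For $r\le1$ the field $X=-\varphi(|y|/r)e_n$ is allowed in \eqref{stat}, and
\[
\sum_{i,j}T_{ij}\partial_iX_j=\frac1r\Big|\varphi'\Big(\frac{|y|}r\Big)\Big|\Big(\nu_n|F_k|^2-2\langle\iota_\nu F_k,\iota_{e_n}F_k\rangle\Big).
\]
In the limit, $\int|\varphi'(|y|/r)|\,\nu_n\,d\mu\le0$ for all $r\le1$. Since $\mu$ is carried by $\{y_n\ge0\}$, its restriction to $B_{1/2}$ is carried by $\{y_n=0\}$. But $\mu$ is absolutely continuous by Proposition \ref{noconc}, so $\mu(B_{1/2})=0$. Proposition \ref{ereg} now applies to $A_k$ on $B_{1/4}$ for large $k$.
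\end{proof}

\subsection{The size of the singular set}
Let $D=\R^n$. Define the \emph{regularity scale} $\rho(x)$ as the supremum of the $r\le1$ such that $A$ is regular on $B_r(x)$ with $|F|\le r^{-2}$ there. Put $\rho=0$ on the set $S$ of points which are not regular. The function $\rho$ is $1$-Lipschitz, and
\begin{equation}\label{rho}
|F|\le\rho^{-2},\qquad\rho\le\dist(\cdot,S).
\end{equation}

We recall the result of \cite{W}. In it, balls and $\theta$ are taken in the metric $h$, and $\theta$ carries the factor $e^{cr^2}$ which makes it monotone. A point $z$ is an \emph{$(\e,s)$-cone tip} if $|\theta(z,2s)-\theta(z,2\e s)|\le\e$. The connection is \emph{$(j,\e)$-symmetric} in $B_s(x)$ if $B_{s/2}(x)$ contains $j+1$ such tips, each at distance at least $\tau(n)s$ from the affine span of the preceding ones, whose span meets $B_{s/10}(x)$. Here $\tau(n)>0$ is a fixed constant. Let $S^j_{\e,r}$ be the set of $x\in B_1$ such that $A$ is $(j+1,\e)$-symmetric in no ball $B_s(x)$ with $r\le s\le1$.
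\begin{theorem}[Wang \cite{W}]\label{wang}
Let $B_{16}$ be a Riemannian ball with sectional curvatures at most $100^{-2}$ in absolute value and injectivity radius at least $100$. Let $A\in L^2_{loc}$ satisfy $\int_{B_{16}}|F_A|^2\le\Lambda$ and be critical under the variations $\Phi_t^*A$. Then
\[
\Vol\big(B_r(S^j_{\e,r})\cap B_1\big)\le C(n,\Lambda,\e)\,r^{n-j},
\]
and $\bigcap_{r>0}S^j_{\e,r}$ is $j$-rectifiable.
\end{theorem}

\begin{lemma}\label{symmetric}
For every $\Lambda$ there is $\e>0$ such that $\rho(0)\ge\e$ for every $\e$-minimizer on $B_8$ which has energy at most $\Lambda$ and is $(n-4,\e)$-symmetric in $B_1$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples $A_k$ with $\e_k\to0$, and let $\mu$ and $\Sigma$ be as in Proposition \ref{noconc}. Along a subsequence the cone tips converge to affinely independent points $z_0,\dots,z_{n-4}\in\overline B_{1/2}$. By monotonicity, $r^{4-n}\mu(B_r(z_i))$ is constant for $0<r<2$.

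Formula \eqref{mono} then implies $\iota_{x-z_i}F_k\to0$ in $L^2(B_1)$. Subtracting, $\iota_vF_k\to0$ in $L^2(B_1)$ for all $v$ in the $(n-4)$-dimensional space $V$ spanned by the $z_i-z_0$. Testing \eqref{stat} with $X=\pm\zeta v$, for $\zeta\in C_c^\infty(B_1)$, gives $\partial_v\mu=0$ in $B_1$.

If $0\in\Sigma$, it follows that $V\cap B_1\subset\Sigma$, which contradicts $\Hm^{n-4}(\Sigma)=0$. So $0\notin\Sigma$. Then the regularity scales of the $A_k$ at $0$ are bounded below, contrary to their choice.
\end{proof}

\begin{proposition}\label{size}
For every $\Lambda$ there are $\kappa,C>0$ with the following property. If $A$ is a $\kappa$-minimizer on $B_{20}$ with energy at most $\Lambda$, then $S\cap B_{1/2}$ is $(n-5)$-rectifiable, and
\[
\Vol\big(\{\rho<r\}\cap B_{1/2}\big)\le Cr^5\qquad\text{for all }r>0 .
\]
\end{proposition}
\begin{proof}
For small $\kappa$ the metric extends from $B_{18}$ to $\R^n$ so as to satisfy the hypotheses of Theorem \ref{wang}. By Lemma \ref{morrey}, $\theta(x,8s)\le C(\Lambda+1)$ for $x\in B_{1/2}$ and $s\le1$. Take $\e$ from Lemma \ref{symmetric} for this bound, and let $\kappa\le\e$. After rescaling, that lemma gives $\{\rho<\e r\}\cap B_{1/2}\subset S^{n-5}_{\e,r}$ for all $r<1$. Apply Theorem \ref{wang}.
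\end{proof}

\section{Universal bounds and the solution of the Plateau problem}\label{s:univ}
\subsection{Cutting off a connection in a layer of variable thickness}
\begin{lemma}\label{layer}
Let $A\in\A(\Omega)$, and let $t$ and $\gamma\ge0$ be Lipschitz functions with $\gamma^{-1}\in L^2$. Suppose that $|dt|$, $|d\gamma|$, $\gamma|A|$ and $\gamma^2|F_A|$ are at most $C_0$. Then there is a form $A'\in L^2$ with $F_{A'}\in L^1$, equal to $A$ on $\{t\le0\}$ and to $0$ on $\{t\ge\gamma\}$, such that
\[
\int_{\{t>0\}}|F_{A'}|^2\le C(C_0)\int_{\{0<t<\gamma\}}\gamma^{-4}.
\]
If the right side is finite, then $A'\in\A(\Omega)$.
\end{lemma}
\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\zeta=\chi(t/\gamma)$. Approximating $\gamma$ by $\gamma+1/j$ shows that $\zeta\in W^{1,2}$, with $|d\zeta|\le C\gamma^{-1}1_{\{0<t<\gamma\}}$. For $A'=\zeta A$, fact (a) of Section \ref{calculus} gives
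\[
F_{A'}=\zeta F_A+d\zeta\wedge A+(\zeta^2-\zeta)A\wedge A ,
\]
and the claims follow.
\end{proof}

\subsection{The universal energy bound}
\begin{proposition}\label{universal}
Let $G$ be simply connected, $D=\R^n$ and $\kappa\le\e_0$. Every $\kappa$-minimizer on $B_1$ satisfies $\int_{B_{1/2}}|F|^2\le C(n,G)$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} \textit{A singular gauge.}
Consider first a $\kappa$-minimizer on $B_4$, of energy $E$. If $x\in B_3$ and $\rho(x)<r\le c$, then $\theta(x,r/c)>\e_0$ by Proposition \ref{ereg}. Integrating in $x$ gives $\Vol(\{\rho<r\}\cap B_3)\le CEr^4$. Hence
\[
\int_{B_3}\rho^{-3}\le C(1+E)^{3/4}.
\]
Among the closed dyadic cubes $Q'\subset B_3$ with $\operatorname{diam}Q'\le\frac14\min_{Q'}\rho$, take the maximal ones which meet $B_2$. They cover $B_2\setminus S$, and their diameters are comparable to $\rho$, so adjacent cubes have comparable sizes. Subdividing barycentrically, we get a triangulation whose simplices have finitely many shapes up to similarity.

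On $B_3\setminus S$ the form $A$ defines a smooth connection on a smooth bundle. Indeed, a gauge relating two smooth forms is smooth, by the equation $dg=gA^g-Ag$. Apply Lemma \ref{section}, and extend the function $\gamma\le\rho$ by zero on $S$. Then $\gamma$ is Lipschitz on $B_2$, with $|d\gamma|\le C$. The section is a map $g\in W^{1,2}_{loc}(\{\gamma>0\},G)$, and
\[
|A^g|\le\frac C\gamma,\qquad\int_{B_2}\gamma^{-3}\le C(1+E)^{3/4}.
\]
We have $|dg|\le C(|A|+\gamma^{-1})\in L^2$, and the closed set $\{\gamma=0\}$ is $\Hm^{n-1}$-null. So $g$ is a gauge on $B_2$.

\medskip\noindent\textbf{Step 2.} \textit{Comparison.}
For $1<s<2$ apply Lemma \ref{layer} to $A^g$, with $t=s-|x|$. By minimality,
\[
\int_{B_1}|F|^2\le C\int_{\{s-\gamma<|x|<s\}}\gamma^{-4}.
\]
Integration over $s$ gives $\int_{B_1}|F|^2\le C\int_{B_2}\gamma^{-3}\le C(1+E)^{3/4}$.

\medskip\noindent\textbf{Step 3.} \textit{Absorption.}
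Now let $A$ be a $\kappa$-minimizer on $B_1$, and let $m$ be the supremum of $\theta(x,r)$ over all $B_{8r}(x)\subset B_{3/4}$. It is finite by Lemma \ref{morrey}. For such $x$ and $r$, cover $B_{4r}(x)$ by a bounded number of balls of radius $r/2$ centred in it. These balls enter the supremum, so $\theta(x,4r)\le Cm$. Step 2, rescaled, gives $m\le C(1+m)^{3/4}$. Thus $m\le C$, and a covering of $B_{1/2}$ finishes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{anyG}}
\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \textit{Existence.}
Apply Lemma \ref{section} to a smooth triangulation of $\partial M$, with $\rho=1/2$. It gives a $W^{1,2}$ section of $P$ in which $\nabla_0$ is represented by a form $\phi'$ with $|\phi'|\le C/\gamma$, where $\gamma\le1/2$ and $\int_{\partial M}\gamma^{-3}<\infty$.

Apply Lemma \ref{layer} to $\pi^*\phi'$, with $t$ the collar coordinate, and extend the result by zero. Its energy is at most $C\int_{\partial M}\gamma^{-3}$, so it belongs to $\A^{\phi'}(M)$. We have $\phi=(\phi')^u$ for a gauge $u$ on $\partial M$, and Lemma \ref{HL} extends $u\circ\pi$ from $\hat M\setminus M$ to $\hat M$. Hence $\A^\phi(M)\ne\emptyset$, and Theorem \ref{closure} provides a minimizer.

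\medskip\noindent\textbf{Step 2.} \textit{Regularity.}
Let $A$ be any minimizer, and $S$ the closed set of points which are not regular. By Proposition \ref{boundary}, $S\cap\partial M=\emptyset$. The transition maps between the local gauges in which $A$ is smooth are themselves smooth, up to the boundary. They define a smooth bundle over $M\setminus S$, with a smooth Yang-Mills connection.

Outside $M$ these gauges are the ones given by smooth local sections of $P$. Taking traces, the transition maps restrict on $\partial M$ to those of $P$, and the connection restricts to $\nabla_0$. This proves part 1.

Near an interior point, Lemma \ref{morrey} bounds the rescaled energies at all small scales. So Proposition \ref{size} applies at a small enough scale. Cover the compact set $S$ by finitely many of the resulting balls; outside them $F$ is bounded. Part 2 now follows from \eqref{rho}.

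Near a compact set $K\subset M\setminus\partial M$, Proposition \ref{universal} bounds the rescaled energies by $C(n,G)$, at all scales below one that depends only on $M$, $h$, $K$ and $G$. The covering of $K$ and the constants of Proposition \ref{size} then depend only on these data. This proves part 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anyG}]
The proof of parts 1 and 2 used only Section \ref{s:reg}, where $G$ is arbitrary. It remains to prove existence. Split $\g=\mathfrak z\oplus\g'$ into its centre and its semisimple part. The form $a$, the curvature and the energy split accordingly.

The central problem is to minimize $\|F_{\nabla_0}^{\mathfrak z}+da\|_{L^2}$ over forms with values in a flat bundle and zero tangential trace. It has a solution because, by Hodge theory, $d$ has closed range on such forms.

Let $G'$ be the compact simply connected group with Lie algebra $\g'$. The group $G$ acts on $G'$ by automorphisms, and the $W^{1,2}$ sections of $\hat P\times_GG'$ act as gauges on the semisimple part. In a local trivialization they are maps into $G'$. The proof of Lemma \ref{coercive} changes the gauge in one chart at a time, so it applies here and gives a minimizing sequence bounded in $L^2$. We conclude by part 1 of Theorem \ref{closure}, applied in charts.
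\end{proof}

\appendix
\section{Cutting off gauges}
The following is a consequence of the projection method of Hardt and Lin.
\begin{lemma}\label{HL}
Let $G$ be simply connected and let $\Omega$ be a relatively compact Lipschitz domain in a Riemannian manifold. Let $u\in W^{1,2}(\Omega,G)$, let $\psi:\overline\Omega\to[0,1]$ be smooth, and let $W\subset\Omega$ be measurable. Then there is $\tilde u\in W^{1,2}(\Omega,G)$ with $\tilde u=u$ on $\{\psi=1\}$ and
\[
|\tilde u-1|\le C\psi|u-1|,\qquad\|d\tilde u\|_{L^2(W)}\le C\|du\|_{L^2(W)}+C\|(u-1)d\psi\|_{L^2(W)},
\]
where $C$ depends only on $G$.
\end{lemma}
\begin{proof}
By \cite[Lemma 6.1 and the proof of Theorem 6.2]{HL} there is a family of retractions $R_v$ onto $G$, with $v$ in a small ball of matrices, having the following properties. Each $R_v$ is defined and locally Lipschitz on a fixed large cube, minus the translate by $v$ of a polyhedron of codimension $3$. The $R_v$ are uniformly Lipschitz near $G$, and $\fint|dR_v(y)|^2dv\le C$ for all $y$ in the convex hull of $G$. In particular $|R_v(y)-g|\le C|y-g|$ for all $g\in G$.

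Approximate $f=1+\psi(u-1)$ in $W^{1,2}$ by smooth maps $f_j$ into that convex hull. For a.e.\ $v$ we have $R_v\circ f_j\in W^{1,2}$. By Fubini's theorem and Chebyshev's inequality, we can choose $v_j$ so that $\|d(R_{v_j}\circ f_j)\|_{L^2}\le C\|df_j\|_{L^2}$ holds both on $\Omega$ and on $W$. A weak limit $\tilde u$ of these maps satisfies the gradient bound. It also satisfies $|\tilde u-1|\le C|f-1|$ and $|\tilde u-u|\le C|f-u|$.
\end{proof}

\section{Singular trivializations}
\begin{lemma}\label{section}
Let $G$ be simply connected and $m\ge4$. Consider a locally finite simplicial complex made of smooth $m$-simplices in a Riemannian $m$-manifold, a positive $1$-Lipschitz function $\rho$, and a smooth connection $\nabla$ on a principal $G$-bundle over a neighbourhood of the complex. Suppose that on each $m$-simplex $\Delta$, of diameter $\ell$,
\[
C_0^{-1}\ell\le\rho\le C_0\ell,\qquad|F_\nabla|\le C_0\rho^{-2}.
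\]
Suppose also that, after scaling by $1/\ell$, barycentric coordinates are $C_0$-bi-Lipschitz on $\Delta$.

Then there are a continuous function $0\le\gamma\le\rho$, Lipschitz on each simplex and vanishing only on a polyhedron of codimension $4$, and a section $\sigma$, locally Lipschitz on $\{\gamma>0\}$, such that
\[
|d\gamma|\le C,\qquad|\nabla\sigma|\le\frac C\gamma,\qquad\int_\Delta\gamma^{-3}\le C\int_\Delta\rho^{-3}.
\]
Here $C=C(m,G,C_0)$, and $|\nabla\sigma|$ is the norm of the connection form in the section $\sigma$.
\end{lemma}
\begin{proof}
Segments are taken in barycentric coordinates. Trivialize the bundle over each simplex by a radial gauge. By Lemma \ref{radial}(1) the connection form is then bounded by $C/\ell$, and the transport $U(x,y)$ is $C/\ell$-Lipschitz in each variable.

We have $\pi_0(G)=\pi_1(G)=\pi_2(G)=0$, the last because $G$ is a Lie group. So for $j\le3$ every $L$-Lipschitz map from the boundary of the standard $j$-simplex to $G$ has an $L'$-Lipschitz extension. The constant $L'$ depends only on $L$ and $G$: such maps form a compact set in $C^0$, and nearby maps are joined by short geodesics. By induction over the skeleta we obtain a section $\sigma_3$ over the $3$-skeleton with $|\nabla\sigma_3|\le C/\rho$.

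Let $\lambda_{(1)}\ge\lambda_{(2)}\ge\dots$ be the barycentric coordinates $\lambda_i$ of $x$ in decreasing order, and put $\tau=\lambda_{(1)}-\lambda_{(5)}$. Where $\tau>0$, let $R(x)$ be the point whose barycentric coordinates are proportional to $(\lambda_i-\lambda_{(5)})_+$. It lies in the $3$-skeleton. These definitions agree on common faces, and $|dR|\le C/\tau$. Set
\[
\sigma(x)=U(x,R(x))\,\sigma_3(R(x)),\qquad\gamma=\rho\tau .
\]
The first two estimates follow. Finally, $\tau<s$ forces five coordinates to lie within $s$ of each other. Hence $\Vol(\Delta\cap\{\tau<s\})\le Cs^4\Vol(\Delta)$, which gives the third.
\end{proof}

\end{document}
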